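# Murphy's law for codimension one foliations on projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of codimension one holomorphic foliations on $\mathbb P^n$, $n\ge 3$, is universal in the sense of Mnëv. Up to affine factors, every scheme of finite type over $\overline{\mathbb Q}$ occurs in it as an open subscheme, in every sufficiently large degree. Hence its singularities are arbitrary, its irreducible components have arbitrary stable birational type, and the absolute Galois group of $\mathbb Q$ permutes the components faithfully. We also show that in degree $D$ there are at least $\exp(c\sqrt D\log D)$ components.

## 1. Introduction

A codimension one foliation of degree $D$ on $\mathbb P^n=\mathbb P^n_{\mathbb C}$ is given by a form $\omega\in H^0(\Omega^1_{\mathbb P^n}(D+2))$ that has no zeros in codimension one and satisfies $\omega\wedge d\omega=0$. These conditions define a locally closed subscheme
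$$\operatorname{Fol}_D(\mathbb P^n)\subset \mathbb P H^0(\Omega^1_{\mathbb P^n}(D+2)),$$
which is defined over $\mathbb Q$. For $n=2$ it is open in a projective space. For $n\ge3$, describing its irreducible components has been a central problem since Jouanolou [J].

This problem motivates the study of split tangent sheaves by Giraldo and Pan-Collantes [GP]: together with conditions on the singular set, splitting gives stability under deformation and so produces components [CCGL, CP]. The question recorded in [GP], whether a locally free tangent sheaf must split, was answered negatively in [FJV]. Here we address the underlying problem of what the components can be.

### Previous results

The components are classified for $D\le1$ by Jouanolou [J] and for $D=2$ by Cerveau and Lins Neto [CL]. For $D=3$, da Costa, Lizarbe and Pereira [CLP] found all 18 components whose general member has no rational first integral. On $\mathbb P^3$, six of these are generically non-reduced; they were the first such examples.

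In arbitrary degree, the main known families are:

- rational and logarithmic components [GL, Ca];
- components with split tangent sheaf [CCGL, CP];
- generic pull-backs from $\mathbb P^2$ [CLE];
- branched and weighted pull-backs [CS, GMQV, MP].

To my knowledge, every component described so far is unirational. The best lower bound I know for the number of components is $\exp(c\sqrt D)$. It comes from the logarithmic components, which are indexed by partitions of $D+2$.

### New results

Schemes over $\overline{\mathbb Q}$ are regarded as complex schemes by base change.

**Theorem A.** *Let $n\geq3$ and let $Y$ be a nonempty scheme of finite type over $\overline{\mathbb Q}$. For every sufficiently large $D$ there are an open subscheme $\mathcal U\subset\operatorname{Fol}_D(\mathbb P^n)$ and a surjective morphism $\mathcal U\to Y$ with the following property. Every point of $\mathcal U$ has a Zariski neighbourhood isomorphic, over $Y$, to an open subscheme of some $Y\times\mathbb A^N$.*

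**Corollary B.** *Fix $n\ge3$.*

1. *The spaces $\operatorname{Fol}_D(\mathbb P^n)$ satisfy Murphy's law [Va] in characteristic zero: up to smooth factors, every singularity of a scheme of finite type over $\mathbb Q$ occurs on one of them.*
2. *For every irreducible variety $V$ over $\overline{\mathbb Q}$ and every large $D$, some generically reduced component of $\operatorname{Fol}_D(\mathbb P^n)$ is birational to $V\times\mathbb P^N$ for some $N$. In particular, there are components that are not unirational.*
3. *Every positive integer is the multiplicity of some component.*
4. *The group $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts faithfully on the set of components of $\coprod_D\operatorname{Fol}_D(\mathbb P^n)$.*

Every component is defined over $\overline{\mathbb Q}$. So (2) determines exactly which stable birational types occur.

**Theorem C.** *There is a constant $c>0$ such that, for all $n\geq 3$ and all large $D$, the scheme $\operatorname{Fol}_D(\mathbb P^n)$ has at least $\exp(c\sqrt D\log D)$ irreducible components.*

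Thus the logarithmic components form a vanishing proportion of all components.

### Method

Take a plane foliation that leaves an arrangement of lines $L_j$ invariant. Pull it back by a rational map $\mathbb P^n\dashrightarrow\mathbb P^2$ that ramifies along one hyperplane above each $L_j$. We prove that every deformation of the pull-back has the same form, and that concurrent lines stay concurrent. The Mnëv–Lafforgue theorem then applies.

Transporting Mnëv's theorem through branched maps is Vakil's strategy [Va]. Pull-backs totally ramified over coordinate lines were studied by Costa e Silva [CS]. Ramifying along only one component of each preimage lets us handle arbitrary arrangements. The use of periods to study first-order deformations goes back to Ilyashenko [I].

All our foliations are pull-backs from the plane. They are therefore consistent with the conjecture of Cerveau and Lins Neto that every codimension one foliation is transversely projective or a pull-back from a surface.

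## 2. The construction

Put $S=\mathbb C[y_0,y_1,y_2]$ and $R=\mathbb C[X_0,\dots,X_n]$, with $n\ge3$. We identify twisted forms with homogeneous polynomial forms killed by the radial field.

Consider an arrangement of $s\ge4$ distinct lines whose first four are in general position. Its *type* $\tau$ is the list of its concurrent triples. The *realization scheme* $\mathcal R_\tau\subset(\check{\mathbb P}^2)^s$ parametrizes lines $L_j=\{\ell_j=0\}$ such that:

- the first four are given by $y_0,\ y_1,\ y_2,\ y_0+y_1+y_2$;
- $\det(\ell_i,\ell_j,\ell_l)$ is zero for the triples in $\tau$ and invertible for all other triples.

Let $\mathcal H\subset(\check{\mathbb P}^n)^s$ be the open set of tuples of hyperplanes $H_j=\{f_j=0\}$ in general position. Put $\mathcal B=\mathcal R_\tau\times\mathcal H$. Fix integers
$$m_1,\dots,m_s\ge2,\qquad \nu\ge s+2,\qquad k>\textstyle\sum m_j, \tag{1}$$
and set
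$$e=k(\nu+2),\qquad D=e-2-\textstyle\sum(m_j-1).\tag{2}$$

A *datum* consists of a point $(\ell,f)\in\mathcal B$, a nonzero form $\alpha=\sum a_i\,dy_i\in H^0(\Omega^1_{\mathbb P^2}(\nu+2))$, and a nonzero triple $F\in R_k^3$, such that for every $j$
$$\alpha|_{L_j}=0\qquad\text{and}\qquad \ell_j(F)=f_j^{m_j}g_j\ \text{ for some } g_j\in R. \tag{$C_j$}$$
Here $\alpha|_{L_j}$ is the restriction as a 1-form, so the first condition says that $L_j$ is invariant. For fixed $(\ell,f)$ the conditions are linear. They define a vector space $\mathcal A$ of forms $\alpha$ and a vector space $\mathcal F$ of triples $F$. The same equations define the scheme of data up to scalars,
$$\mathcal P\subset \mathcal B\times\mathbb PH^0(\Omega^1_{\mathbb P^2}(\nu+2))\times\mathbb P(R_k^3).$$

By $(C_j)$ we can write $\alpha=a\,d\ell_j+\ell_j\beta$. Hence $f_j^{m_j-1}$ divides $F^*\alpha$, and
$$\Omega:=F^*\alpha=P\,\omega,\qquad P=\prod f_j^{m_j-1},\qquad \omega\in H^0(\Omega^1_{\mathbb P^n}(D+2)).$$
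This holds over any base, because any two of the $f_j$ are locally part of a basis of linear forms. Every twisted 1-form on $\mathbb P^2$ is integrable and $P$ is not a zero divisor, so $\omega$ is integrable.

Let $\mathcal P^*\subset\mathcal P$ be the open subscheme where $F$ is a regular sequence and $\omega$ has no zeros in codimension one. We obtain a morphism
$$\pi:\mathcal P^*\longrightarrow\operatorname{Fol}_D(\mathbb P^n).$$

**Theorem 2.1 (stability).** *Let $(\ell,f)\in\mathcal B(\mathbb C)$ be arbitrary. Choose $F\in\mathcal F$ general, and then $\alpha\in\mathcal A$ general. Then the datum lies in $\mathcal P^*$, and $\pi$ is smooth at it.*

Sections 3–5 prove this theorem.

## 3. General data

Fix $(\ell,f)$ and put $L=\bigcup L_j$. Let $U=\mathbb P^n\setminus V(F)$, and let $\varphi:U\to\mathbb P^2$ be the map given by $F$. Write $\Gamma_q$ for its scheme-theoretic fibre over $q$. Put $G_j=\{g_j=0\}$ and $K_j=H_j\cap G_j$.

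In an affine chart $\{y_0\ne0\}$, for any choice of linear coordinates, we use affine coordinates $x,y$. We dehomogenize by $y_0$ and $F_0$ without changing notation, and we usually omit $\varphi^*$. We write
$$\alpha=v_1\,dy-v_2\,dx,\qquad v=v_1\partial_x+v_2\partial_y,\qquad \delta=\operatorname{div}v,$$
so that $d\alpha=\delta\,dx\wedge dy$. A local vector field on $U$ is *vertical* if it kills $x$ and $y$.

Call $z\in U$ *tame* if $g_j(z)\neq0$ whenever $z\in H_j$, and one of the following holds:

- $z$ lies on no $H_j$, and $\varphi$ is a submersion at $z$;
- $z$ lies on exactly one $H_j$, and $\varphi:H_j\cap U\to L_j$ is a submersion at $z$;
- $z$ lies on exactly two hyperplanes $H_i,H_j$.

At a tame point there are holomorphic coordinates $z_1,\dots,z_n$, and affine coordinates centred at $\varphi(z)$, in which
$$\varphi=(z_1^{r_1},z_2^{r_2}),\qquad P=\text{unit}\cdot z_1^{r_1-1}z_2^{r_2-1}.\tag{3}$$
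In the three cases, $(r_1,r_2)$ equals $(1,1)$, $(1,m_j)$ and $(m_i,m_j)$. If $r_1>1$ then $\{x=0\}=L_i$, and if $r_2>1$ then $\{y=0\}=L_j$.

**Lemma 3.1.** *A general $F\in\mathcal F$ has the following properties.*

- **(F1)** *$F$ is a regular sequence. In particular, every $\Gamma_q$ is a nonempty local complete intersection of codimension two.*
- **(F2)** *Over a dense Zariski open set $W\subset\mathbb P^2\setminus L$, the map $\varphi$ is smooth, has irreducible fibres and is topologically locally trivial.*
- **(F3)** *The ideal $(f_j,g_j)$ is prime of height two, and $K_j$ dominates $L_j$. For general $q\in L_j$, both $\Gamma_q\cap H_j$ and $\Gamma_q\cap G_j$ are irreducible.*
- **(F4)** *Tame points are dense in $\Gamma_q$ for every $q=L_i\cap L_j$, and for all but finitely many other $q\in L$.*

*Proof.* Let $I\subset\{1,\dots,s\}$ with $|I|\le2$. Take the $\ell_i$, $i\in I$, among the coordinates, and put $Q_I=\prod_{j\notin I}f_j^{m_j}$. Without leaving $\mathcal F$, we may add arbitrary multiples of $Q_I$, independently, to the $g_i$ ($i\in I$) and to the remaining components of $F$. By (1), these multiples form very ample linear systems on $\{Q_I\ne0\}$. So Bertini's theorems apply on this open set to these three forms. All the properties in question are constructible, so it suffices to obtain them by such perturbations.

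(F1). On the stratum of points lying on $H_i$ exactly for $i\in I$, the set $V(F)$ is cut out by $3-|I|$ general equations. The remaining strata have codimension at least three. So $V(F)$ has codimension three.

(F2). For fixed $q\notin L$, the fibre $\Gamma_q$ misses every $H_j$ and is cut out by two general equations. It is irreducible because $n\ge3$. Hence, for general $F$, the general fibre is irreducible. Now apply generic smoothness and generic topological triviality [Ve, Cor. 5.1].

(F3). Taking $I=\{i,j\}$ shows that $g_j$ does not vanish identically on $H_i\cap H_j$. Taking $I=\{j\}$ then shows that $g_j$ cuts out a reduced irreducible divisor on $H_j$. The ratio of the other two components of $F$ is general, so it is nonconstant on $K_j$. If $q\in L_j$ lies on no other line, then $\Gamma_q$ misses the other $H_i$. Its intersections with $H_j$ and $G_j$ are general hypersurface sections of irreducible varieties of dimension at least two, so they are irreducible.

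(F4). Fix $q\in L$. Outside $\bigcup H_j$, the fibre is cut out by two general equations, so it is smooth. On the open stratum of a hyperplane $H_j$ that it meets, it is cut out in $H_j$ by one general equation. That intersection is smooth, and $g_j$ vanishes on none of its components. Finally, neither $g_i$ nor $g_j$ vanishes identically on $H_i\cap H_j$. So for each $q$, tame points are dense in $\Gamma_q$ for general $F$. Apply this to the finitely many intersection points, and use constructibility on $\mathcal F\times L_j$ for the rest. ∎

Fix such an $F$. We need two more normal forms.

By (F3), at a general point of $K_j$ there are coordinates $(x,f,g,z_4,\dots,z_n)$ with
$$H_j=\{f=0\},\qquad G_j=\{g=0\},\qquad \varphi=(x,f^{m_j}g).\tag{4}$$
The fields $w=f\partial_f-m_jg\partial_g$ and $\partial_{z_4},\dots,\partial_{z_n}$ are vertical.

Next, let $C\subset\mathbb P^2$ be any irreducible curve. Near a general point $q\in C$, take holomorphic coordinates with $C=\{y=0\}$. By (F1), every component of $\varphi^{-1}(C)$ dominates $C$. By generic smoothness, at a general point of each component of $\Gamma_q$ there are coordinates with
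$$\varphi=(z_1,z_2^r)\quad\text{for some } r\ge1.\tag{5}$$

### Periods

Choose a small ball $\Delta\subset W$, centred at the origin of an affine chart, over which $\varphi$ is topologically trivial. Let $E\subset H^0(\Omega^1_{\mathbb P^n}(e))$ be the space of forms whose dehomogenization is closed on every fibre over $\Delta$. A form $\eta\in E$ has *periods*
$$u_\gamma(q)=\int_{\gamma_q}\eta,\qquad q\in\Delta,\quad \gamma\in H_1(\Gamma_0,\mathbb Z).$$

Cover a loop by a cyclic chain of product charts for $\varphi$. In each chart, $\eta=dh_i$ along the fibres, with $h_i$ holomorphic. Then locally $u_\gamma=\sum(h_i-h_{i+1})$, where each difference is a function on the base. In particular $u_\gamma$ is holomorphic. Let $E_0\subset E$ be the subspace on which all periods vanish.

Let $\Sigma$ be the finite set of fractions $i/m_j$ with $1\le i\le m_j$ and $1\le j\le s$.

**Lemma 3.2.** *A general $\alpha\in\mathcal A$ has the following properties.*

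- **(A1)** *At every zero $q$ of $\alpha$, the eigenvalues $\lambda,\mu$ of $v$ are nonzero, and $t\lambda+t'\mu\ne0$ for all $t,t'\in\Sigma$. Moreover, tame points are dense in $\Gamma_q$.*
- **(A2)** *The only irreducible invariant curves contained in $\mathbb P^2\setminus W$ are the $L_j$.*
- **(A3)** *If every period $u$ of a form $\eta\in E$ satisfies $v(u)=\delta u$, then $\eta\in E_0$.*

*Proof.* Let $q$ be a point of an affine chart. Take a polynomial vector field of degree at most two that is tangent to the lines $L_j$ through $q$. Multiply it by the equations of the other lines. Since $\nu\geq s+2$, the result defines an element of $\mathcal A$. Thus $\mathcal A$ realizes:

- every 1-jet at a point outside $L$;
- every 1-jet $(c_0+c_1x+c_2y)\partial_x+c_3y\partial_y$ at a point lying on exactly one line $\{y=0\}$;
- the radial 1-jet at an intersection point of lines.

Vanishing at $q$ imposes two conditions in the first case and one in the second. Failure of the eigenvalue conditions imposes one more. A dimension count shows that a general $\alpha$ has no such bad zero. It also shows that $\alpha$ has no zero in $\mathbb P^2\setminus(W\cup L)$ or in the exceptional set of (F4). At an intersection point, the eigenvalue conditions are open and hold for the radial jet. This proves (A1).

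For each of the finitely many curves in $\mathbb P^2\setminus W$ other than the $L_j$, invariance is a nontrivial linear condition on $\alpha$. This proves (A2).

The equations $v(u_\gamma)=\delta u_\gamma$ are bilinear in $(\alpha,\eta)$. They define a Zariski closed subset of $\mathcal A\times\mathbb P(E/E_0)$, whose image in $\mathcal A$ is closed. So for (A3) it suffices to find one $\alpha\in\mathcal A$ for which $v(u)=\delta u$ has no nonzero holomorphic solution near $0$.

Take $v=(\prod\ell_j)\,v_0$, where $v_0=x^2\partial_x+(y-x)\partial_y$ is Euler's vector field. After dividing $u$ by the unit $\prod\ell_j$, the equation becomes $v_0(u)=(1+2x)u$. In the formal coordinate
$$\hat y=y-\sum_{i\ge1}(i-1)!\,x^i$$
we have $v_0=x^2\partial_x+\hat y\partial_{\hat y}$. Writing $u=\sum u_i(x)\hat y^i$ gives
$$x^2u_i'+iu_i=(1+2x)u_i.$$
Hence $u_i=0$ for $i\ne1$, and $u=cx^2\hat y$. This series diverges unless $c=0$. ∎

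Fix such an $\alpha$ until the end of Section 5.

**Lemma 3.3.** *The form $\omega$ has no zeros in codimension one, and $\omega|_{H_j}=0$ for every $j$.*

*Proof.* By (F1), a prime divisor of $\mathbb P^n$ dominates either $\mathbb P^2$ or a curve. The form $\Omega$ does not vanish along the divisor if its image meets $W$, or if its image is a non-invariant curve. By (A2), only the divisors $H_j$ and $G_j$ remain.

Write $\alpha=a\,d\ell_j+\ell_j\beta$. Then $a|_{L_j}\neq0$, because the zeros of $\alpha$ are isolated. Both assertions now follow from
$$\Omega/f_j^{m_j-1}=a(F)\,(m_jg_j\,df_j+f_j\,dg_j)+f_jg_j\,F^*\beta .\qquad∎$$

## 4. First-order deformations

Identify $S$ with $\mathbb C[F_0,F_1,F_2]\subset R$. Since $F$ is a regular sequence, $R$ is a free graded $S$-module with a basis containing $1$. Write $R=S\oplus R'$ accordingly. Then
$$\varphi_*\mathcal O_U=\mathcal O_{\mathbb P^2}\oplus\mathcal V,$$
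where $\mathcal V$ is a direct sum of line bundles and $H^0(\mathcal V(\nu+2))=R'_e$. We write $\mathfrak m_q$ for the maximal ideal of $q\in\mathbb P^2$, and $\mathcal O_z$ for the analytic local ring of $z\in U$.

**Lemma 4.1.** *Let $\sigma$ be a section of $\mathcal V$ near $q$, and let $c\in\mathbb C$. Suppose that every irreducible component of $\Gamma_q$ contains a point $z$ with $\sigma-c\in\mathfrak m_q\mathcal O_z$. Then $\sigma\in\mathfrak m_q\mathcal V$ and $c=0$.*

*Proof.* By (F1), $\Gamma_q$ has no embedded components. So $\sigma-c$ is zero in $\mathcal O(\Gamma_q)=\mathbb C\oplus\mathcal V/\mathfrak m_q\mathcal V$. ∎

Let $T$ be the space of forms $\eta\in H^0(\Omega^1_{\mathbb P^n}(e))$ that satisfy the linearized integrability equation
$$\Omega\wedge d\eta+\eta\wedge d\Omega=0.\tag{6}$$
This equation is unchanged when $\Omega$ and $\eta$ are multiplied by the same function. So it may be read in any local trivialization.

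**Lemma 4.2.** *For each $\eta\in T$ there is a unique $h\in R'_e$ such that $\eta=dh$ along the general fibres of $\varphi$. Moreover, in each affine chart there is a rational function $b(x,y)$ such that*
$$\eta(\tilde v)=\tilde v(h)-\delta h+b\tag{7}$$
*for every local lift $\tilde v$ of $v$.*

*Proof.* **Step 1: a local identity.** Wedging (6) with $dx$ and with $dy$ gives $dx\wedge dy\wedge d\eta=0$. So $\eta$ is closed on the smooth fibres, and $\eta\in E$.

Let $h$ be any local primitive along the fibres. Write $\eta=dh+\beta_1dx+\beta_2dy$, where the $\beta_i$ are functions on the source. Equation (6) becomes
$$d(\beta_1v_1+\beta_2v_2+\delta h)\wedge dx\wedge dy=0.$$
Thus $b=\beta_1v_1+\beta_2v_2+\delta h$ is locally constant on the fibres, and (7) holds. This computation is valid in any holomorphic coordinates and any trivialization on the base.

**Step 2: a rational primitive.** Along a cyclic chain of charts, (7) gives
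$$(v-\delta)(h_i-h_{i+1})=b_{i+1}-b_i.$$
Summing, every period satisfies $v(u)=\delta u$. By (A3), all periods vanish.

Let $\Bbbk\subset\mathbb C$ be a countable field over which $F$, $\eta$ and the chart are defined. Choose $q\in\Delta$ with coordinates algebraically independent over $\Bbbk$. The smooth affine variety $\Gamma_q$ is then a base change of the generic fibre over $\Bbbk(x,y)$.

By the algebraic de Rham theorem [Gr], $\eta|_{\Gamma_q}$ is the differential of a regular function. Membership in the image of a linear map is unaffected by field extension, so $\eta$ is exact on the generic fibre. Discarding the $\mathcal O_{\mathbb P^2}$-component of a primitive, we obtain a primitive $h$ that is a rational section of $\mathcal V(\nu+2)$. Since the general fibres are irreducible, $h$ is unique and $b\in\mathbb C(x,y)$.

**Step 3: $h$ has no poles.** Let $q$ be a general point of an irreducible curve $C=\{y=0\}$. We claim that there is a meromorphic germ $u$ at $q$ such that $h-u$ is holomorphic at some point of each component of $\Gamma_q$. By (A2), one of the following cases applies.

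*(a) $C$ meets $W$.* Then $\Gamma_q$ is irreducible and $\varphi$ is a submersion along it. The vertical derivatives of $h$ are holomorphic, since they are values of $\eta$. So the polar part of $h$ depends only on $x$ and $y$.

*(b) $C=L_j$.* By (F3), the two components of $\Gamma_q$ meet at a point where (4) holds. Expand $h$ there as a Laurent series in $f$ and $g$. The function $w(h)=\eta(w)$ is holomorphic, and
$$w(f^ig^l)=(i-m_jl)f^ig^l.$$
So every non-holomorphic monomial of $h$ is a power of $y=f^{m_j}g$. Its coefficient depends only on $x$, because the derivatives $\partial_{z_i}h$ are holomorphic.

*(c) $C$ is not invariant.* Choose coordinates and a trivialization in which $\alpha=dx$ and $C=\{y=0\}$. By Step 1 and the irreducibility of the general fibres, $\beta_2$ is a meromorphic function on the base. At a point where (5) holds, the function
$$\eta(\partial_{z_2})=\partial_{z_2}h+\beta_2(z_1,z_2^r)\,rz_2^{r-1}$$
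is holomorphic. A derivative has no residue, so $\beta_2\,dy$ has no residue. Thus $\beta_2=-\partial_yu$ for a meromorphic germ $u$, which we choose once for all components. At each such point $\partial_{z_2}(h-u)$ is holomorphic, and hence so is $h-u$.

This proves the claim. Suppose that $h$ has a pole of order $p\ge1$ along $C$. Take $y$ to be an algebraic local equation of $C$, and put $\sigma=y^ph$. Then $y^pu$ is holomorphic, and Lemma 4.1 applies with $c=(y^pu)(q)$. So $\sigma$ vanishes at the general point of $C$, contradicting the choice of $p$. Hence $h$ is a regular section of $\mathcal V(\nu+2)$. ∎

For $\dot\alpha\in H^0(\Omega^1_{\mathbb P^2}(\nu+2))$ and $\dot F\in R_k^3$, define the *standard form* $\operatorname{st}(\dot\alpha,\dot F)\in T$ by
$$(F+\varepsilon\dot F)^*(\alpha+\varepsilon\dot\alpha)=\Omega+\varepsilon\operatorname{st}(\dot\alpha,\dot F),\qquad\varepsilon^2=0 .$$
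No condition $(C_j)$ is imposed on $(\dot\alpha,\dot F)$. In a chart, let $\xi$ be the section of $\varphi^*T_{\mathbb P^2}$ defined by $\dot F$. Cartan's formula gives
$$\operatorname{st}(\dot\alpha,\dot F)=\dot\alpha+d(\alpha(\xi))+i_\xi d\alpha+(\nu+2)(\dot F_0/F_0)\,\Omega.\tag{8}$$
A primitive along the fibres is therefore $\alpha(\xi)$, the dehomogenization of $\sum a_i(F)\dot F_i$.

**Proposition 4.3.** *Let $\eta\in T$. Suppose that, for each pair $i\neq j$, the form $\eta$ is the sum of a standard form and a form divisible by $f_i^{m_i-1}f_j^{m_j-1}$. Then*
$$\eta=\operatorname{st}(\dot\alpha,\dot F)+\rho\,\omega$$
*for some $\dot\alpha$, some $\dot F$, and some $\rho\in R_{\deg P}$.*

*Proof.* Let $h$ and $b$ be as in Lemma 4.2. Let $q$ be a zero of $\alpha$, and let $z\in\Gamma_q$ be tame. In the coordinates (3), the field $v$ lifts to
$$\tilde v=\frac{v_1}{r_1z_1^{r_1-1}}\,\partial_{z_1}+\frac{v_2}{r_2z_2^{r_2-1}}\,\partial_{z_2}.$$
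The axes over which $\varphi$ ramifies are invariant. So $\tilde v$ is holomorphic, with coefficients in $(z_1,z_2)$. It preserves the ideal $\mathfrak q=\mathfrak m_q\mathcal O_z=(z_1^{r_1},z_2^{r_2})$.

We claim that $\eta(\tilde v)\in\mathfrak q$. By (8), a standard form takes on $\tilde v$ the value
$$\dot\alpha(v)+\tilde v(\alpha(\xi))-\delta\,\alpha(\xi)\in\mathfrak q.$$
A form divisible by $z_1^{r_1-1}z_2^{r_2-1}$ takes a value in $z_1^{r_1-1}z_2^{r_2-1}(z_1,z_2)\subset\mathfrak q$. Since $z$ lies on at most two of the $H_j$, the hypothesis proves the claim.

By (7), $b$ is holomorphic at $z$, hence at $q$. By (A1), $\delta(q)=\lambda+\mu\ne0$. Put $c=b(q)/\delta(q)$, which does not depend on $z$. Then (7) gives
$$(\tilde v-\delta)(h-c)\in\mathfrak q .$$

The ring $\mathcal O_z/\mathfrak q$ is free over $\mathbb C\{z_3,\dots,z_n\}$, with basis $z_1^iz_2^l$ for $0\le i<r_1$ and $0\le l<r_2$. The operator $\tilde v-\delta$ is diagonal in this basis, with eigenvalues
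$$-\Big(1-\frac i{r_1}\Big)\lambda-\Big(1-\frac l{r_2}\Big)\mu .$$
These are nonzero by (A1), so $h-c\in\mathfrak q$. Tame points are dense in $\Gamma_q$. Lemma 4.1 therefore yields
$$h\in\mathfrak m_q\mathcal V\quad\text{and}\quad b(q)=0\qquad\text{for every zero $q$ of $\alpha$}.\tag{9}$$

Let $Z$ be the zero scheme of $\alpha$. It is finite and reduced by (A1). Its homogeneous ideal is $(a_0,a_1,a_2)$; see [CO] and [GP, §3]. Indeed, this follows from the Euler sequence and the sequence
$$0\to\mathcal O(1-\nu)\to T_{\mathbb P^2}\to\mathcal I_Z(\nu+2)\to0,$$
because line bundles on $\mathbb P^2$ have no $H^1$.

By (9), the coefficients of $h$ in an $S$-basis of $R'$ vanish on $Z$. Hence $h=\sum a_i(F)\dot F_i$ for some $\dot F\in R^3_k$. Subtracting $\operatorname{st}(0,\dot F)$ from $\eta$ preserves the hypothesis, so we may assume $h=0$.

Now $\eta\wedge\Omega=\varphi^*\Theta$, where $\Theta=b\,dx\wedge dy$ is a rational section of $\Omega^2_{\mathbb P^2}(2\nu+4)$. By (5), a pole of $\Theta$ would give a pole of $\varphi^*\Theta$. So $\Theta$ is regular, and it vanishes on $Z$ by (9). The Koszul sequence
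$$0\to\mathcal O\to\Omega^1_{\mathbb P^2}(\nu+2)\xrightarrow{\ \wedge\alpha\ }\mathcal I_Z\otimes\Omega^2_{\mathbb P^2}(2\nu+4)\to0$$
shows that $\Theta=\dot\alpha\wedge\alpha$ for some $\dot\alpha$. Thus $(\eta-F^*\dot\alpha)\wedge\omega=0$. By Lemma 3.3, $\eta-F^*\dot\alpha$ is a polynomial multiple of $\omega$. ∎

The next result shows that the lines and the ramification persist.

**Proposition 4.4.** *Suppose that $\eta=\operatorname{st}(\dot\alpha,\dot F)$ is congruent, modulo $f_j^{m_j-1}$, to a polynomial multiple of $\omega$. Then there are linear forms $\dot\ell$ and $\dot f$ such that*
$$(\ell_j+\varepsilon\dot\ell,\ f_j+\varepsilon\dot f,\ \alpha+\varepsilon\dot\alpha,\ F+\varepsilon\dot F)$$
*satisfies $(C_j)$ over $\mathbb C[\varepsilon]/(\varepsilon^2)$.*

*Proof.* Drop the index $j$ from $f,g,m,H,K$. Choose coordinates with $\ell_j=y_2$, so that $F_2=f^mg$. We use the primitive $h=\sum a_i(F)\dot F_i$. Since $y_2$ divides $a_0$ and $a_1$, we have $h\equiv a_2(F)\dot F_2$ modulo $F_2$.

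Work at a general point of $K$, in the coordinates (4). There $a_2(F)$ is a unit. Put $\mathfrak a=f^{m-1}(f,g)$. Vertical fields annihilate $\omega$, so the hypothesis gives
$$w(h)\in\mathfrak a,\qquad\partial_{z_i}h\in(f^{m-1}).$$
A monomial $f^ig^l\notin\mathfrak a$ has $i<m$. Its $w$-weight $i-ml$ is therefore nonzero unless $i=l=0$. It follows that $h$ is congruent modulo $\mathfrak a$ to a function of $x$ alone. The same is true of $a_2(F)$, because $y\in\mathfrak a$. Hence
$$\dot F_2\equiv\psi(x)\pmod{\mathfrak a}\tag{10}$$
for some holomorphic germ $\psi$.

In particular, $\dot F_2|_H$ is constant along the general fibres of $H\cap U\to L_j$, which are irreducible by (F3). So it is the pull-back of a rational section of $\mathcal O_{L_j}(1)$. This section has no poles, because $H\cap U\to L_j$ is surjective by (F1). Thus $\dot F_2\equiv-\dot\ell(F)$ modulo $f$, for a linear form $\dot\ell(y_0,y_1)$.

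Take $y_2+\varepsilon\dot\ell$ as the new third coordinate. This changes $(\dot\alpha,\dot F)$ but not $\eta$, and it reduces us to the case $\psi=0$. Then (10) says that $\dot F_2\in\mathfrak a$ locally. So $f^{m-1}$ divides the polynomial $\dot F_2$, and the quotient vanishes on $K$. Since $(f,g)$ is prime,
$$\dot F_2=f^{m-1}(mg\dot f+f\dot g)$$
for some forms $\dot f$ and $\dot g$. Equivalently,
$$F_2+\varepsilon\dot F_2=(f+\varepsilon\dot f)^m(g+\varepsilon\dot g).$$

It remains to show that $\dot\alpha|_{L_j}=0$. The form $(F+\varepsilon\dot F)^*\alpha$ is divisible by $(f+\varepsilon\dot f)^{m-1}$. So $\operatorname{st}(0,\dot F)$, like $\eta$, is a multiple of $\omega$ modulo $f^{m-1}$. By Lemma 3.3, both restrict to zero on $H$, and hence so does their difference $F^*\dot\alpha$. Since $H$ dominates $L_j$, we get $\dot\alpha|_{L_j}=0$. ∎

## 5. Proof of the stability theorem

The datum lies in $\mathcal P^*$ by (F1) and Lemma 3.3. We check the infinitesimal criterion for smoothness.

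Let $A'\to A$ be a surjection of local Artin $\mathbb C$-algebras whose kernel $\mathbb C\varepsilon$ is killed by the maximal ideal. Suppose we are given a deformation of the datum over $A$, with associated form $\omega_A$, and an integrable lift $\omega'$ of $\omega_A$ to $A'$. We must lift the datum so that it induces $\omega'$ up to a unit.

**Step 1: partial lifts.** Choose arbitrary lifts $\ell_j',f_j',\alpha',F'$, and put $P'=\prod (f_j')^{m_j-1}$.

For each two-element set $I$ there is also a lift $(\alpha^I,F^I)$ that satisfies $(C_j)$, with respect to $\ell'_j$ and $f_j'$, for both $j\in I$. To see this, take the two forms $\ell_j'$ as coordinates. The conditions on $\alpha$ are then linear with constant coefficients, so $\alpha$ lifts. For $F$, lift the two $g_j$ and the third component arbitrarily. The form $(F^I)^*\alpha^I$ is divisible by $P'_I=\prod_{j\in I}(f_j')^{m_j-1}$.

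We will use the following remark. If $\varepsilon\theta$ is divisible by $P_I'$, then $\theta$ is divisible by $P_I=\prod_{j\in I}f_j^{m_j-1}$. This holds because $P_I'$ is not a zero divisor modulo $\varepsilon$.

**Step 2: $\omega'$ is a pull-back.** Write
$$P'\omega'-(F')^*\alpha'=\varepsilon\eta .$$
Both forms on the left are integrable, so $\eta\in T$.

For each $I$, the difference $(F^I)^*\alpha^I-(F')^*\alpha'$ is $\varepsilon$ times a standard form. The difference $P'\omega'-(F^I)^*\alpha^I$ is divisible by $P_I'$. So $\eta$ satisfies the hypothesis of Proposition 4.3. After correcting $(\alpha',F')$ by the pair $\varepsilon(\dot\alpha,\dot F)$ which that proposition provides, we have
$$(F')^*\alpha'=(P'-\varepsilon\rho)\,\omega'.\tag{11}$$

**Step 3: the conditions $(C_j)$ persist.** Fix $j$ and choose $I\ni j$. Write $(\alpha',F')=(\alpha^I,F^I)+\varepsilon(\dot\alpha,\dot F)$, with a new pair $(\dot\alpha,\dot F)$. By (11),
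$$\varepsilon\big(\operatorname{st}(\dot\alpha,\dot F)+\rho\,\omega\big)=P'\omega'-(F^I)^*\alpha^I,$$
and the right side is divisible by $P'_I$. So Proposition 4.4 applies and gives $\dot\ell,\dot f$.

Adding $\varepsilon$ times a tangent vector to a solution of $(C_j)$ over $A'$ gives another solution. Hence $(\alpha',F')$ satisfies $(C_j)$ with respect to
$$\ell''_j=\ell_j'+\varepsilon\dot\ell,\qquad f''_j=f'_j+\varepsilon\dot f.$$
We do this for every $j$. The pair $(\alpha',F')$ does not change in the process.

**Step 4: concurrences persist.** Suppose that $L_i,L_j,L_l$ meet at $q$. A 1-form that restricts to zero on two transverse lines vanishes at their intersection. So the $A'$-points $L_i''\cap L_j''$ and $L_i''\cap L_l''$ are both zeros of $\alpha'$ lifting $q$.

By (A1), $q$ is a nondegenerate zero of $\alpha$, so it has exactly one such lift. The two points therefore coincide, and $\det(\ell_i'',\ell_j'',\ell_l'')=0$ in $A'$. A projective transformation congruent to the identity modulo $\varepsilon$ restores the normalization of the first four lines. We have thus lifted the datum to an $A'$-point of $\mathcal P^*$.

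**Step 5: the lift induces $\omega'$.** Let $P''$ and $\omega''$ be associated with the lifted datum. By (11), $P''\omega''=(P'-\varepsilon\rho)\omega'$. Write $P''=P'-\varepsilon\rho+\varepsilon\dot P$ and $\omega''=\omega'+\varepsilon\dot\omega$. Then $\dot P\omega+P\dot\omega=0$.

By Lemma 3.3, $P$ divides $\dot P$. They have the same degree, so $\dot\omega\in\mathbb C\omega$. Hence $\omega''$ is a unit multiple of $\omega'$. This proves Theorem 2.1. ∎

## 6. Recovering the datum from the foliation

Let $\mathcal P^\circ\subset\mathcal P^*$ be the open subscheme on which $\pi$ is smooth. By Theorem 2.1, it surjects onto $\mathcal B$.

Call a datum in $\mathcal P^\circ$ *hyperbolic* if the general fibre of $\varphi$ is irreducible and $\alpha$ has a nondegenerate zero with non-real eigenvalue ratio. By the proof of Lemma 3.2, the second condition holds on a nonempty Euclidean open subset of $\mathcal A$. So hyperbolic data are Zariski dense in every fibre of $\mathcal P^\circ\to\mathcal B$, and hence in $\mathcal P^\circ$.

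**Lemma 6.1.** *Let $p$ be a hyperbolic datum. Let $p'$ be a point of $\mathcal P^*$ for the same integers $s,m_j,\nu,k$, possibly for another type. If $p$ and $p'$ define the same foliation, then their arrangements are projectively equivalent up to relabelling. If moreover the $m_j$ are pairwise distinct, then $p=p'$.*

*Proof.* A component of a general fibre of $\varphi'$ is tangent to the foliation. Its image under $\varphi$ is therefore a point or an invariant algebraic curve of $\alpha$.

In the second case $\alpha$ would have infinitely many invariant algebraic curves, hence a rational first integral by Darboux's theorem [J]. A non-real eigenvalue ratio excludes this. So the components of the general fibres of $\varphi'$ are fibres of $\varphi$. Thus $\varphi'=\chi\circ\varphi$ for a dominant rational self-map $\chi$ of $\mathbb P^2$.

Represent $\chi$ by coprime forms. Since $\varphi$ contracts no divisor to a point, the forms $\chi(F)$ are coprime. So they are proportional to $F'$, and comparing degrees shows that $\chi\in\mathrm{PGL}_3$.

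The forms $\alpha$ and $\alpha'$ have isolated zeros, since otherwise their pull-backs would have a factor of degree at least $k>\deg P$. So $\alpha$ and $\chi^*\alpha'$, which define the same foliation, are proportional. Hence $P$ and $P'$ are proportional. The hyperplanes $H_j$ and $H'_j$ thus agree up to a permutation preserving the $m_j$.

Since $L_j$ is the image of $H_j$, the map $\chi$ carries one arrangement to the other. If the $m_j$ are distinct, the permutation is trivial. Then $\chi$ fixes four lines in general position, so it is the identity. ∎

**Proposition 6.2.** *If the $m_j$ are pairwise distinct, then $\pi:\mathcal P^\circ\to\operatorname{Fol}_D(\mathbb P^n)$ is an open immersion.*

*Proof.* The morphism is smooth, and its fibre through each hyperbolic datum is a single point. Such data are dense, so $\pi$ is étale.

The complement of the diagonal in $\mathcal P^\circ\times_{\operatorname{Fol}}\mathcal P^\circ$ is open, so its projection to $\mathcal P^\circ$ is open. By Lemma 6.1, this projection contains no hyperbolic datum, so it is empty. Thus $\pi$ is an étale monomorphism, that is, an open immersion. ∎

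## 7. The parameter scheme

The scheme $\mathcal R_\tau$ may be non-reduced, so we need the following statement scheme-theoretically.

**Proposition 7.1.** *Suppose that $\nu$ is large in terms of $\tau$, and that $k$ is large in terms of $\tau$, $n$ and the $m_j$. Then $\mathcal P$ is the fibre product over $\mathcal B$ of the projectivizations of two vector bundles.*

*Proof.* Work over a small affine open set $\operatorname{Spec}B\subset\mathcal B$. The spaces $\mathcal A$ and $\mathcal F$ consist of the twisted sections of the kernels of
$$\Omega^1_{\mathbb P^2_B/B}\longrightarrow\bigoplus_j\Omega^1_{L_j/B},\qquad\qquad \mathcal O_{\mathbb P^n_B}^3\xrightarrow{\ (\ell_j)\ }\bigoplus_j\mathcal O/(f_j^{m_j}).$$
The sources and targets are flat over $B$. We show that the cokernels are flat too.

The first map is surjective away from the intersection points of the lines. By the definition of $\mathcal R_\tau$, concurrent lines pass through a common section. Locally they are therefore given by $y=c_jx$, with all differences $c_i-c_j$ invertible.

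In these coordinates the map is graded. It sends a homogeneous form $p_1dx+p_2dy$ to the values of $xp_1+yp_2$ at the points $(1,c_j)$. In each degree, its cokernel is thus the cokernel of a Vandermonde matrix with an invertible maximal minor, which is free.

For the second map, work near a point lying on $H_j$ exactly for $j\in I$. Take the dehomogenized $f_j$, $j\in I$, among the affine coordinates $z$. The map is then the direct sum, over all monomials $z^a$, of the maps
$$(\ell_j)_{j\in I_a}:B^3\to B^{I_a},\qquad I_a=\{j\in I: a_j<m_j\}.$$
By the definition of $\mathcal R_\tau$, each of these matrices locally has an invertible minor such that all larger minors are zero in $B$. Its cokernel is therefore locally free.

It follows that both kernels are flat and commute with base change. By Serre vanishing and the base change theorem, their sufficiently high twists have locally free direct images, compatible with base change. These direct images are subbundles of the trivial bundles with fibres $H^0(\Omega^1_{\mathbb P^2}(\nu+2))$ and $R_k^3$. The proposition follows. ∎

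## 8. Proofs of the main results

We use Lafforgue's scheme-theoretic form of Mnëv's theorem [Mn]; see [L, Théorème I.14], and [Car, §5] for another proof. We state it dually, for lines.

> **Mnëv–Lafforgue theorem.** For every affine scheme $Y_0$ of finite type over $\mathbb Z$, there are a type $\tau$ and an integer $N$ such that $\mathcal R_\tau$ is isomorphic to an open subscheme of $Y_0\times\mathbb A^N$ that surjects onto $Y_0$.

We need only its base change to $\mathbb C$.

**Proof of Theorem A.** Replacing $Y$ by the disjoint union of a finite affine open cover, we may assume that $Y$ is affine. It is defined over a number field. Regard a model over that field as a $\mathbb Q$-scheme and clear denominators. This exhibits $Y$ as an open and closed subscheme of $(Y_0)_{\mathbb C}$, with $Y_0$ affine of finite type over $\mathbb Z$. So it suffices to treat $Y=(Y_0)_{\mathbb C}$.

Take $\tau$ from the Mnëv–Lafforgue theorem, and fix a large $\nu$. Put $m_j=j$ for $2\le j\le s$, and let $m_1$ range over $s+1,\dots,s+\nu+2$. In each case the $m_j$ are pairwise distinct. The values of $m_1$ cover all residues modulo $\nu+2$. So every large $D$ has the form (2) for one of these finitely many choices, with $k$ large enough for (1) and Proposition 7.1.

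By Proposition 6.2, $\mathcal U=\mathcal P^\circ$ is an open subscheme of $\operatorname{Fol}_D(\mathbb P^n)$. The composite
$$\mathcal P^\circ\to\mathcal R_\tau\times\mathcal H\to\mathcal R_\tau\to Y$$
is surjective by Theorem 2.1. By Proposition 7.1, it has the required local form. ∎

**Proof of Corollary B.** Statement (1) holds because $\mathcal U\to Y$ is smooth and surjective.

For (2), take $Y=V$. A nonempty open subscheme of $V\times\mathbb A^N$ is then open in $\operatorname{Fol}_D(\mathbb P^n)$, and its closure is the required component. If $V$ is a curve of positive genus, this component is not unirational.

For (3), take $Y=\operatorname{Spec}\overline{\mathbb Q}[t]/(t^r)$.

For (4), let $\sigma\ne1$ be an element of the Galois group. Choose an elliptic curve $V$ over $\overline{\mathbb Q}$ whose $j$-invariant is moved by $\sigma$. The element $\sigma$ carries a component birational to $V\times\mathbb P^N$ to one birational to $V^\sigma\times\mathbb P^N$. Their Albanese varieties are not isomorphic, so the two components are different. ∎

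**Proof of Theorem C.** Let $D$ be large. Put
$$t=\lfloor\sqrt D/6\rfloor,\qquad s=3t,\qquad \nu=s+2,\qquad m_2=\dots=m_s=2.$$
Choose $m_1\in\{2,\dots,s+5\}$ so that (2) holds for an integer $k$. Then
$$k\ge D/(s+4)>3s+3\ge\textstyle\sum m_j,$$
so (1) holds.

Take $t$ lines with no three concurrent. Choose an ordered list of $2t$ distinct intersection points of these lines. Through each of these points draw one further, otherwise general, line. Different lists give different types. For $t\geq10$ there are at least $(t^2/4)^{2t}$ lists. Up to relabelling, the number of types is therefore at least
$$\frac{(t^2/4)^{2t}}{(3t)!}\ \ge\ \Big(\frac t{432}\Big)^t .$$

For each type, $\pi(\mathcal P^\circ)$ is a nonempty open subset of $\operatorname{Fol}_D(\mathbb P^n)$, by Theorem 2.1 and the openness of smooth morphisms. If two of these open sets meet, their intersection contains the image of a hyperbolic datum. By Lemma 6.1, the two types then agree up to relabelling.

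We thus obtain at least $(t/432)^t$ pairwise disjoint nonempty open sets. An irreducible component meets at most one of them. Since $t=\lfloor\sqrt D/6\rfloor$, the theorem follows. ∎
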